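\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The sharp localized restriction theorem for elliptic quadrics\\ in odd dimensions and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

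\begin{document}
\maketitle

\begin{abstract}
Let $d\ge3$ be odd and let $S\subseteq\F_p^d$ be a sphere or paraboloid of elliptic type. We prove that
\[
\|(f\,d\sigma)^\vee\|_{L^2(A)}^2\lesssim\Big(1+\sqrt{|A|/p^{(d-1)/2}}\Big)\|f\|_{L^2(S,d\sigma)}^2
\]
for every $A\subseteq\F_p^d$. For paraboloids with $p\equiv3\pmod 4$ this is sharp at every support size. The estimate is stronger than the $L^2$ restriction conjecture, and it fails over $\F_{p^3}$. We also prove that conjecture, $R_S^*(2\to\frac{2d+6}{d+1})\lesssim1$, in all odd dimensions, for elliptic spheres over prime fields and for elliptic paraboloids over every finite field of odd order. As an application, we obtain a pinned distance theorem at the exponent $d/2+1/6$ for distances in one square class. The proofs apply the Hodge index theorem to covers of the Hermitian surface constructed by the polynomial method.
\end{abstract}

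\tableofcontents

\section{Introduction}

\subsection{Background and main results}

Let $\F=\F_q$ have odd characteristic $p$, and fix a nontrivial additive character $\chi$. Give a nonempty set $S\subseteq\F^d$ its uniform probability measure $d\sigma$, and give $\F^d$ counting measure. For $f:S\to\C$ and $g:\F^d\to\C$, put
\[
(f\,d\sigma)^\vee(x)=\frac1{|S|}\sum_{\xi\in S}f(\xi)\chi(x\cdot\xi),\qquad
\widehat g(\xi)=\sum_{x\in\F^d}g(x)\chi(-x\cdot\xi).
\]
Implied constants depend only on $d$. We write $R_S^*(2\to r)\lesssim1$ if $\|(f\,d\sigma)^\vee\|_{L^r(\F^d)}\lesssim\|f\|_{L^2(S,d\sigma)}$ for all $f$.

The problem of finding the admissible $r$ goes back to Mockenhaupt and Tao \cite{MT}. For paraboloids and for spheres of nonzero radius, the Stein--Tomas argument gives $r\ge(2d+2)/(d-1)$ \cite{MT,IK}. In even dimensions the correct exponent is $(2d+4)/d$. For spheres this was proved by Pham and Xue, first in $\F_p^4$ \cite{PX4} and then in general \cite{PXeven}. For paraboloids, see \cite{RS,IKL,LewII}.

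This paper concerns odd dimensions, and we write $d=2m+3$ with $m\ge0$. If the quadric contains an affine subspace of dimension $m+1$, the Stein--Tomas exponent is sharp. We call the remaining quadrics \emph{elliptic}. They are:
\begin{itemize}
\item the paraboloids $\{(\xi,Q(\xi)):\xi\in\F^{d-1}\}$, where $Q$ is nondegenerate and not split;
\item the spheres $\{\xi\in\F^d:Q(\xi)=j\}$, where $Q$ is nondegenerate, $j\ne0$, and the form $Q(\xi)-jz^2$ in $d+1$ variables is not split.
\end{itemize}
Let $\eta$ be the quadratic character. For the sum of squares, the first condition says that $d\equiv q\equiv3\pmod4$, and the second that $\eta((-1)^{(d-1)/2}j)=-1$.

The largest affine subspaces of an elliptic quadric have dimension $m$, and the conjectured range is $r\ge(2d+6)/(d+1)$. The most studied case is the Mockenhaupt--Tao conjecture $R^*(2\to3)\lesssim1$ for the paraboloid in $\F_q^3$ with $-1$ a nonsquare. The range $r>18/5$ was obtained in \cite{MT}. The exponent was lowered to $32/9$ by Rudnev and Shkredov \cite{RS} over prime fields and by Lewko \cite{LewI} over all fields. Over prime fields, Lewko then reached $r>176/51$ \cite{LewII}, and finally $r>10/3$ by means of a sharp Szemer\'edi--Trotter theorem \cite{LewST}; see also Miao and Xie \cite{MX}. For elliptic spheres, the sharp estimates with target $L^4$ are in \cite{PXodd}, which also surveys the $L^2$ results for special classes of functions.

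Pham and Xue \cite{PX4} proposed a finer question, motivated by pinned distances: how much of the $L^2$ mass of an extension can lie on a set of given size? For $A\subseteq\F^d$, let $K_S(A)$ be the least constant such that
\begin{equation}\label{eq:K}
\|(f\,d\sigma)^\vee\|_{L^2(A)}^2\le K_S(A)\,\|f\|_{L^2(S,d\sigma)}^2
\end{equation}
for all $f$. By duality, it is also the least constant such that $\|\widehat g\|_{L^2(S,d\sigma)}^2\le K_S(A)\|g\|_2^2$ for all $g$ supported on $A$. Their localized exponent is
\[
\Lambda_S(\vartheta)=\tfrac12\log_q\max_{|A|\le q^\vartheta}K_S(A).
\]
Fourier decay and Plancherel's theorem give
\begin{equation}\label{eq:ST}
K_S(A)\lesssim\min\big\{1+|A|/q^{(d-1)/2},\,q\big\}.
\end{equation}
For the non-elliptic quadrics in odd dimensions, an affine subspace shows that \eqref{eq:ST} is sharp. Our main result replaces the ratio in \eqref{eq:ST} by its square root in the elliptic case.

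\begin{theorem}\label{thm:local}
Let $p$ be an odd prime, let $d\ge3$ be odd, and let $S\subseteq\F_p^d$ be an elliptic sphere or paraboloid. For every $A\subseteq\F_p^d$,
\[
K_S(A)\lesssim1+\sqrt{\frac{|A|}{p^{(d-1)/2}}}.
\]
\end{theorem}

For paraboloids, this determines the localized exponent at every scale.

\begin{theorem}\label{thm:sharp}
Let $p\equiv3\pmod4$ be prime and let $S\subseteq\F_p^d$ be an elliptic paraboloid. Then $\Lambda_S(\vartheta)=\Lambda_{\rm ell}(\vartheta)+O(1/\log p)$ uniformly for $0\le\vartheta\le d$, where
\[
\Lambda_{\rm ell}(\vartheta)=
\begin{cases}
0,&0\le\vartheta\le\frac{d-1}2,\\[1mm]
\frac14\big(\vartheta-\frac{d-1}2\big),&\frac{d-1}2\le\vartheta\le\frac{d+3}2,\\[1mm]
\frac12,&\frac{d+3}2\le\vartheta\le d.
\end{cases}
\]
\end{theorem}

Theorem~\ref{thm:local} contains more information than the restriction conjecture. In dimension three, the conjecture gives $K_S(A)\lesssim|A|^{1/3}$. This exceeds $1+\sqrt{|A|/p}$ by a power of $p$ whenever $|A|=p^\vartheta$ with $0<\vartheta<3$. In terms of level sets, the theorem says that if $\|f\|_{L^2(S,d\sigma)}=1$, then
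\[
\big|\{x:|(f\,d\sigma)^\vee(x)|>\lambda\}\big|\lesssim\lambda^{-2}+p^{-(d-1)/2}\lambda^{-4}.
\]
Thus, in every odd dimension, the values have a fourth-power tail above their mean square size $p^{-(d-1)/2}$, apart from the term $\lambda^{-2}$. The theorem is false over $\F_{p^3}$ (Remark~\ref{rem:subfield}).

The global estimate is not affected by subfields, and for paraboloids we prove it over every field.

\begin{theorem}\label{thm:global}
Let $d\ge3$ be odd. Let $S$ be an elliptic paraboloid in $\F_q^d$ with $q$ any odd prime power, or an elliptic sphere in $\F_p^d$ with $p$ an odd prime. Then
\[
R_S^*(2\to r)\lesssim1\quad\Longleftrightarrow\quad r\ge\frac{2d+6}{d+1}.
\]
\end{theorem}

Together with \cite{IK,PXeven}, this gives the exact $L^2$ extension range of every sphere of nonzero radius, in every dimension, over prime fields. In dimension three, Theorem~\ref{thm:global} follows from a trace inequality on algebraic surfaces. Write $\mult_y(P)$ for the order of vanishing of a polynomial $P$ at $y$.

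\begin{theorem}\label{thm:trace}
Let $S\subseteq\F_q^3$ be an elliptic paraboloid, or an elliptic sphere with $q$ prime. If $P\in\overline\F_q[y_1,y_2,y_3]$ is nonzero and $\deg P<q/6$, then
\[
\sum_{y\in\F_q^3}\mult_y(P)\,|(f\,d\sigma)^\vee(y)|^2\le3\deg P\;\|f\|_{L^2(S,d\sigma)}^2.
\]
\end{theorem}

We finish with an application to distances. Let $Q$ be a nondegenerate quadratic form on $\F_p^d$, and put $\Delta_y(E)=\{Q(x-y):x\in E\}$. Let $\cE$ be the set of $t\ne0$ for which $\{Q=t\}$ is elliptic. This is one of the two square classes.

\begin{theorem}\label{thm:pinned}
Let $d\ge3$ be odd, let $E,F\subseteq\F_p^d$ with $E\neq\varnothing$, and let $0<\delta<1$. With at most
\[
O\bigg(\frac{p^d}{\delta^3|E|}\Big(1+\sqrt{|F|/p^{(d-1)/2}}\Big)\bigg)
\]
exceptions, every $y\in F$ satisfies one of the following:

\textup{(i)} fewer than $\delta|E|$ points $x\in E$ have $Q(x-y)\in\cE$;

\textup{(ii)} $\Delta_y(E)$ contains all but at most $\delta p$ elements of $\cE$.

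In particular, if $F=E$, $\delta$ is fixed and $|E|/p^{d/2+1/6}\to\infty$, the number of exceptions is $o(|E|)$.
\end{theorem}

The exponent $d/2+1/6$ is below the Iosevich--Rudnev exponent $(d+1)/2$ \cite{IR}, which is sharp in odd dimensions \cite{HIKR}. Alternative (i) is therefore necessary. Indeed, if $U$ is a maximal totally isotropic subspace, then $E=U^\perp$ has $p^{(d+1)/2}$ points and no distance in $\cE$.

\subsection{Main ideas}

The previous results in dimension three pass through additive energy or bilinear estimates, and control these by counting. That step discards the oscillation of the coefficients. We keep it by writing the restriction norm as an intersection number.

\paragraph{Intersection numbers.}
Identify $\F^3$ with a space of $2\times2$ Hermitian matrices, complementary to a fixed Hermitian matrix $H$. The rank of $H$ decides whether $S$ is a paraboloid or a sphere. Each Hermitian matrix gives a line on the Hermitian surface $\cH\subseteq\PP^3$. A function $g$ on $\F^3$ then gives a linear combination $\mathbf D$ of these lines, and $\sum_{\xi\in S}|\widehat g(\xi)|^2$ is controlled by $-\mathbf D^2$.

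\paragraph{Separating the lines.}
Suppose that the lines lift to disjoint curves on a cover of $\cH$ of degree $n$, and that their self-intersections stay of order $q$. The lifted curves are orthogonal. The Hodge index theorem shows that pushing them forward costs a factor of at most $n$, so that $K_S(A)\lesssim n$. We find such covers as divisors in a threefold $\cT$, in which the lines have already been separated.

\paragraph{Choice of the cover.}
A polynomial $P$ vanishing on $A$ gives a cover of degree at most $\deg P$. This leads to Theorem~\ref{thm:trace}. For Theorem~\ref{thm:local}, we let the polynomial depend on a point of $\PP^1$, with degree of order $p$. This changes the self-intersections only by a constant factor, and it lowers $n$ from $|A|^{1/3}$ to $\sqrt{|A|/p}$.

\paragraph{The role of the field.}
The Hodge index theorem needs the lifted divisor to have degree zero on each component of the cover. This holds if the components are invariant under translation by $\F H$. Over $\F_p$, invariance is automatic when $n<p$. Over $\F_q$, we prove it for the covers needed in Theorem~\ref{thm:trace}.

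Section~\ref{sec:prelim} contains the preliminaries, and Section~\ref{sec:reduction} the reduction to intersection numbers. Section~\ref{sec:covers} proves the estimate for covers. Sections~\ref{sec:three} and~\ref{sec:higher} treat dimension three and higher dimensions. Section~\ref{sec:pinned} proves the distance theorem.

\subsection{Some remarks}

Several ingredients have earlier sources. The use of the Hodge index theorem to bound character sums goes back to the proofs of the Riemann hypothesis for curves; see \cite[Exercise~V.1.10]{Ha}. Interpolation with an extra direction variable is the starting point of Lewko's incidence theorem \cite{LewST}, and is related to Bogomolov's use of symmetric differentials \cite{Bog}. Choosing multiplicities according to the size of a function follows the method of multiplicities \cite{Dvir,DKSS}. The zero count in Lemma~\ref{lem:AS} is in the style of St\"ohr and Voloch \cite{SV}. Averaging over isotropic subspaces is modelled on the dimension reduction for distances of Pham, Shen and Xue \cite{PSX}. The example for Theorem~\ref{thm:sharp} is a finite field version of the lattice examples for the Schr\"odinger equation \cite{BBCRV}.

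\section{Fourier and geometric preliminaries}\label{sec:prelim}

\subsection{Gaussian sums and the sphere kernel}

Our estimates are unchanged by invertible linear changes of variables and by the choice of $\chi$. When a quadratic form $Q$ is given, we may therefore use its bilinear form $B$, with $B(x,x)=Q(x)$, as the Fourier pairing. Put $S_t=\{Q=t\}$.

\begin{lemma}\label{lem:kernel}
Let $Q$ be nondegenerate on $\F^d$, with $d$ odd. There is a constant $\epsilon$ of modulus one such that, for $t\ne0$,
\begin{equation}\label{eq:salie}
\widehat{\1_{S_t}}(\xi)=q^{d-1}\1_{\{0\}}(\xi)+\epsilon\,\eta(t)\,q^{(d-1)/2}\sum_{z^2=tQ(\xi)}\chi(z).
\end{equation}
Moreover, $|S_0|=q^{d-1}$ and $|\widehat{\1_{S_0}}(\xi)|\le q^{(d-1)/2}$ for $\xi\ne0$.
\end{lemma}

\begin{proof}
Expanding the indicator in additive characters and completing the square gives, for every $t$,
\[
\widehat{\1_{S_t}}(\xi)=q^{d-1}\1_{\{0\}}(\xi)+\epsilon_0\,q^{d/2-1}\sum_{s\ne0}\eta(s)\chi\Big(-st-\frac{Q(\xi)}{4s}\Big),
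\]
with $|\epsilon_0|=1$. For $t=0$, the last sum is a Gauss sum if $Q(\xi)\ne0$ and vanishes otherwise. For $t\neq0$, use Sali\'e's evaluation
\[
\sum_{s\ne0}\eta(s)\chi(\alpha s+\beta/s)=\eta(\alpha)\Big(\sum_s\chi(s^2)\Big)\sum_{z^2=4\alpha\beta}\chi(z),\qquad\alpha\ne0.\qedhere
\]
\end{proof}

It follows that spheres of nonzero radius satisfy $|S|\ge(1-1/q)q^{d-1}$ and $|(d\sigma)^\vee(x)|\lesssim q^{-(d-1)/2}$ for $x\ne0$. Completing the square gives the same bounds for paraboloids. The decay gives the first bound in \eqref{eq:ST}. Plancherel's theorem gives the second, in the form
\begin{equation}\label{eq:planch}
\|(f\,d\sigma)^\vee\|_2^2=\frac{q^d}{|S|}\|f\|_{L^2(S,d\sigma)}^2\le\frac32q\,\|f\|_{L^2(S,d\sigma)}^2.
\end{equation}

\subsection{Intersection theory}

All varieties are over $k=\overline\F_q$. We use three standard facts.

\textbf{(H)} Let $h$ and $\Delta$ be real divisors on a smooth projective surface. If $h^2>0$ and $h\cdot\Delta=0$, then $\Delta^2\le0$. This is the Hodge index theorem \cite[V.1.9 and V.1.9.1]{Ha}.

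\textbf{(R)} Every integral projective surface admits a birational morphism from a smooth projective surface \cite{Lip}.

\textbf{(B)} Let $C$ be a smooth complete curve in a smooth threefold, with normal bundle $\mathcal N$. Let $\beta$ be the blow-up along $C$, with exceptional divisor $\mathsf E$. If an effective divisor $X$ has multiplicity $\mu$ along $C$, its strict transform is $X'=\beta^*X-\mu\mathsf E$, and
\begin{equation}\label{eq:blowup}
\beta_*(\mathsf E\cdot X')=\mu C,\qquad \mathsf E^2\cdot X'=-X\cdot C+\mu\deg\mathcal N.
\end{equation}
These formulas follow from $\beta_*\mathsf E=0$, $\beta_*(\mathsf E^2)=-C$ and $\mathsf E^3=-\deg\mathcal N$; see \cite[Chapters~3 and~4]{Fu}. Since $\mathsf E$ is complete, the threefold need not be.

\section{Hermitian matrices and reduction to intersection numbers}\label{sec:reduction}

In Sections~\ref{sec:reduction}--\ref{sec:three} we take $d=3$. For a matrix or column vector $M$ over $k$, let $M^*$ be the transpose of $M$ with each entry raised to the power $q$. Then $(\omega v)^*=v^*\omega^*$. We write
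\[
\omega=\begin{pmatrix}c&x\\x'&t\end{pmatrix},\qquad \Omega=\{\omega\in M_2(k):\omega^*=\omega\}.
\]
Thus, $\omega\in\Omega$ means that $c,t\in\F$, $x\in\F_{q^2}$ and $x'=x^q$. The space $\Omega$ has dimension four over $\F$, and $\Omega\otimes k=M_2(k)$.

We use two choices of a matrix $H\in\Omega$ and a complement $V$ to $\F H$ in $\Omega$:
\[
\text{(P)}\quad H=\begin{pmatrix}1&0\\0&0\end{pmatrix},\ V=\{c=0\};\qquad\qquad
\text{(S)}\quad H=I,\ V=\{c+t=0\}.
\]
For $[v]\in\PP^1(\F_{q^2})$ with $v^*Hv\ne0$, the formula $\xi_v(\omega)=v^*\omega v/v^*Hv$ defines an $\F$-linear functional on $\Omega$ with $\xi_v(H)=1$. Distinct points $[v]$ give distinct functionals, and hence distinct restrictions to $V$. Let $S_H$ be the set of these restrictions.

\begin{lemma}\label{lem:models}
Every elliptic paraboloid in $\F^3$ is linearly equivalent to $S_H$ in case \textup{(P)}. Every elliptic sphere in $\F^3$ is linearly equivalent to $S_H$ in case \textup{(S)}.
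\end{lemma}

\begin{proof}
Every anisotropic binary form is equivalent to the norm form $\zeta\mapsto\zeta^{q+1}$ on $\F_{q^2}$. In case (P), taking $v=(1,\zeta)^{\mathsf T}$ gives $\xi_v(y)=x\zeta+(x\zeta)^q+t\zeta^{q+1}$ for $y\in V$. This is the paraboloid of the norm form.

In case (S), we have $\xi_v(y)=c\alpha+x\beta+(x\beta)^q$ for $y\in V$, where
\[
\alpha=\frac{v_1^{q+1}-v_2^{q+1}}{v_1^{q+1}+v_2^{q+1}},\qquad\beta=\frac{v_1^qv_2}{v_1^{q+1}+v_2^{q+1}}.
\]
So $S_H$ lies in the sphere $\alpha^2+4\beta^{q+1}=1$. Both sets have $q^2-q$ elements, so they agree. Given an elliptic sphere $\{Q=j\}$, divide $Q$ by $j$ and split off a vector of length one. The remaining binary form is anisotropic, so the sphere has the same equation.
\end{proof}

From now on $S=S_H$, and the physical space is $V$. Consider the Hermitian surface
\[
\cH=\{[v:w]\in\PP^3:v^*w=w^*v\},\qquad v,w\in k^2.
\]
It is smooth of degree $q+1$. For each $\omega\in\Omega$, it contains the line $L_\omega=\{[v:\omega v]:[v]\in\PP^1\}$. For a real function $b$ on $\Omega$, put $\mathbf D_b=\sum_\omega b(\omega)L_\omega$.

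\begin{lemma}\label{lem:identity}
Let $g:V\to\C$. Let $b_1,b_2$ be the real and imaginary parts of the function $y+sH\mapsto g(y)\chi(s)$ on $\Omega$. Then
\[
\sum_{\xi\in S}|\widehat g(\xi)|^2\le-\mathbf D_{b_1}^2-\mathbf D_{b_2}^2.
\]
\end{lemma}

\begin{proof}
Adjunction gives $L_\omega^2=1-q$. Two distinct lines $L_\omega,L_{\omega'}$ meet exactly when $\omega-\omega'$ has rank one. A binary Hermitian form of rank $0$, $1$ or $2$ has respectively $q^2+1$, $1$ or $q+1$ zeros in $\PP^1(\F_{q^2})$. In all cases, therefore,
\[
\big|\{[v]\in\PP^1(\F_{q^2}):v^*(\omega-\omega')v=0\}\big|=q+1-q\,L_\omega\cdot L_{\omega'}.
\]
Fix a representative $v$ of each point. If $b$ is real and $\sum b=0$, expanding the square gives
\[
\sum_{[v]}\sum_{\rho\in\F}\Big(\sum_{\omega:\,v^*\omega v=\rho}b(\omega)\Big)^2=-q\,\mathbf D_b^2.
\]
Add these identities for $b_1$ and $b_2$, and keep only the points with $v^*Hv\ne0$. For such a point and each $\rho\in\F$,
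\[
\sum_{\omega:\,\xi_v(\omega)=\rho}(b_1+ib_2)(\omega)=\sum_{y\in V}g(y)\chi(\rho-\xi_v(y))=\chi(\rho)\,\widehat g(\xi_v).
\]
Its contribution is thus $q|\widehat g(\xi_v)|^2$.
\end{proof}

\section{Covers of the Hermitian surface}\label{sec:covers}

\subsection{A threefold that separates the lines}

Define
\[
\cT=\{([v],\omega)\in\PP^1\times M_2(k):v^*(\omega-\omega^*)=0\},\qquad
\pi([v],\omega)=[v:\omega v].
\]
For $\omega\in\Omega$, the curve $C_\omega=\PP^1\times\{\omega\}$ lies in $\cT$. These curves are pairwise disjoint, and $\pi$ maps $C_\omega$ isomorphically onto $L_\omega$. Put
\[
N(v)=\begin{pmatrix}v_2^{q+1}&-v_1v_2^q\\-v_1^qv_2&v_1^{q+1}\end{pmatrix},\qquad\text{so that}\quad N(v)v=0,\quad v^*N(v)=0.
\]

\begin{lemma}\label{lem:T}
The variety $\cT$ is a smooth irreducible threefold. The map $\pi$ is an $\A^1$-bundle over $\cH\setminus\{v=0\}$, with fibres $\{([v],\omega+\lambda N(v)):\lambda\in k\}$. The normal bundle of each $C_\omega$ in $\cT$ has degree $-2q$.
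\end{lemma}

\begin{proof}
Put $w=\omega v$. The equations of $\cT$ become $v^*\omega=w^*$. On the chart $v=(1,\zeta)^{\mathsf T}$, three of the four scalar equations $\omega v=w$, $v^*\omega=w^*$ give
\[
x'=w_2-t\zeta,\qquad x=w_2^q-t\zeta^q,\qquad c=w_1-x\zeta.
\]
The fourth then reduces to $v^*w=w^*v$. Hence, this chart of $\cT$ is the product of the corresponding chart of $\cH$ with $\A^1_t$. The other chart is symmetric. This proves the first two assertions.

Since $q$-th powers have zero differential, the differential of the defining equations is $v^*d\omega$, which has rank two. The normal bundle of $C_\omega$ is therefore the kernel of the surjection $\mathcal O^{4}\to\mathcal O(q)^{2}$ given by $M\mapsto v^*M$. Its degree is $-2q$.
\end{proof}

The group $\F$ acts on $\cT$ by $\omega\mapsto\omega+sH$, and compatibly on $\cH$ by $[v:w]\mapsto[v:w+sHv]$. We call a subvariety \emph{invariant} if this action preserves it.

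\subsection{The estimate for a cover}

We regard polynomials on $V\otimes k$ as polynomials on $M_2(k)$ that are unchanged by adding multiples of $H$. Let $G(v,y)$ be a polynomial that is homogeneous of degree $a\ge0$ in $v$ and is not identically zero on $\cT$. It defines an effective divisor $\operatorname{div}G$ on $\cT$, preserved by the action of $\F$.

Let $X=\sum_in_iX_i$ be the part of $\operatorname{div}G$ formed by the components that dominate $\cH$. Its degree over $\cH$ is the number of zeros of $G$ on a general fibre, so
\begin{equation}\label{eq:n}
n:=\sum_in_i\deg(X_i\to\cH)\le\deg_\lambda G(v,y+\lambda N(v)).
\end{equation}
Call $y\in V$ \emph{exceptional} if $G(v,y+\lambda N(v))=0$ for all $v$ and $\lambda$. For nonexceptional $y$, let $\mu_y$ be the order of vanishing of $G$ along $C_y$.

\begin{proposition}\label{prop:cover}
Suppose that every $X_i$ is invariant. Let $g:V\to\C$ be supported on nonexceptional points with $\mu_y\ge1$. Then
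\[
\|\widehat g\|_{L^2(S,d\sigma)}^2\le\frac{n(a+2q)}{q-1}\sum_{y\in\operatorname{supp}g}\frac{|g(y)|^2}{\mu_y}.
\]
\end{proposition}

\begin{proof}
Assume $g\ne0$. Below, $\omega=y+sH$ ranges over $\operatorname{supp}g+\F H$.

A prime divisor of $\cT$ that does not dominate $\cH$ is the inverse image of a curve. It contains $C_\omega$ only if it equals $\pi^{-1}(L_\omega)$. Since $y$ is nonexceptional, no component of $\operatorname{div}G-X$ contains $C_\omega$. Hence, $X$ has multiplicity $\mu_y$ along $C_\omega$, we have $n\ge1$, and
\[
X\cdot C_\omega\le\operatorname{div}G\cdot C_\omega=a.
\]

Blow up the disjoint curves $C_\omega$. Let $\mathsf E_\omega$ be the exceptional divisors, and let $X'=\sum n_iX_i'$ be the strict transform of $X$. Lemma~\ref{lem:T} and \eqref{eq:blowup} give
\begin{equation}\label{eq:self}
-\mathsf E_\omega^2\cdot X'\le a+2q\mu_y.
\end{equation}

Take a projective closure of $X_i'$ to which the map to $\cH$ extends, and resolve it by (R). This gives a smooth projective surface $Y_i$ and a generically finite morphism $\pi_i:Y_i\to\cH$. An open subset of $Y_i$ is proper and birational over $X_i'$. The pullback $\mathsf E_{\omega,i}$ of $\mathsf E_\omega$ to this open subset has complete support, so it is a divisor on $Y_i$. For fixed $i$, these divisors have disjoint supports. By the projection formula and \eqref{eq:blowup},
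\[
\sum_in_i\mathsf E_{\omega,i}^2=\mathsf E_\omega^2\cdot X',\qquad
\pi_{i*}\mathsf E_{\omega,i}=\mu_{y,i}L_\omega,\qquad\sum_in_i\mu_{y,i}=\mu_y.
\]
Here $\mu_{y,i}$ is the multiplicity of $X_i$ along $C_\omega$. It does not depend on $s$, because $X_i$ is invariant.

Let $b$ be either of the functions in Lemma~\ref{lem:identity}. Then $\sum_sb(y+sH)=0$ for every $y$. Put $\mathbf D=\mathbf D_b$ and
\[
\Delta_i=\sum_\omega\frac{b(\omega)}{\mu_y}\,\mathsf E_{\omega,i},\qquad\text{so that}\qquad\sum_in_i\,\pi_{i*}\Delta_i=\mathbf D.
\]
Let $h$ be the hyperplane class of $\cH$. We have $(\pi_i^*h)^2>0$, and
\[
\Delta_i\cdot\pi_i^*h=\sum_y\frac{\mu_{y,i}}{\mu_y}\sum_sb(y+sH)=0,\qquad
\pi_i^*\mathbf D\cdot\pi_i^*h=\deg\pi_i\sum_\omega b(\omega)=0.
\]
By (H), $(\Delta_i-n^{-1}\pi_i^*\mathbf D)^2\le0$. Multiply by $n_i$, sum over $i$, and use the projection formula. This gives
\[
0\ge\sum_in_i\Delta_i^2-\frac2n\mathbf D^2+\frac1n\mathbf D^2.
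\]
The disjointness of the supports and \eqref{eq:self} now yield
\[
-\mathbf D^2\le-n\sum_in_i\Delta_i^2\le n\sum_\omega b(\omega)^2\,\frac{a+2q\mu_y}{\mu_y^2}\le n(a+2q)\sum_\omega\frac{b(\omega)^2}{\mu_y}.
\]
Add the inequalities for $b_1$ and $b_2$, and apply Lemma~\ref{lem:identity}. We obtain
\[
\sum_{\xi\in S}|\widehat g(\xi)|^2\le nq(a+2q)\sum_y\frac{|g(y)|^2}{\mu_y}.
\]
Finally, $|S|\ge q(q-1)$.
\end{proof}

\subsection{Invariance of the components}

\begin{lemma}\label{lem:prime}
If $q=p$ and $n<p$, then every $X_i$ is invariant.
\end{lemma}

\begin{proof}
A component that is not invariant has $p$ distinct translates. Each is a component of $X$ and has degree at least one over $\cH$. This forces $n\ge p$.
\end{proof}

The rest of this section is needed only when $q$ is not prime. Put
\[
M=(x-x'^q)(x'-x^q),\qquad\Psi=\frac{M}{t^q-t}.
\]

\begin{lemma}\label{lem:AS}
Let $P\in k[x,x',t]$ be irreducible, not in $k[t]$, and of degree $e<q/6$. Let $Z=\{P=0\}$. There are no $\alpha\in k^\times$ and $\phi\in k(Z)$ with $\phi^p-\phi=\alpha\Psi$.
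\end{lemma}

\begin{proof}
Suppose that such $\alpha$ and $\phi$ exist.

\emph{Step 1: choice of a slice.} Let $r$ be the largest power of $p$ such that $P=P_1(x^r,x'^r,t)$ for some polynomial $P_1$. Let $P_2(x,x',\tau)$ be obtained from $P_1$ by taking $r$-th roots of its coefficients. Then $P_2$ is irreducible, has degree at most $e$, and satisfies $P(x,x',\tau^r)=P_2^r$. We may work on $Z_2=\{P_2=0\}$, with $t=\tau^r$. By the maximality of $r$ and symmetry, we may assume that $\partial_xP_2\ne0$.

Let $l=\deg_xP_2$. Choose $x_0'$ so that $\psi(x,\tau)=P_2(x,x_0',\tau)$ has degree $l$ in $x$ and is separable over $k(\tau)$. The Sylvester determinant of $\psi$ and $\partial_x\psi$ is then a nonzero polynomial in $\tau$, of degree at most $2le$. If $\psi(\cdot,\tau_0)$ has degree $l$ and no simple root, the Sylvester matrix has corank at least $l/2$ at $\tau_0$. This can happen for at most $4e$ values of $\tau_0$. The degree of $\psi(\cdot,\tau_0)$ drops for at most $e$ values.

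Since $5e<q$, some $\tau_0\in\F_q$ gives a simple root. The plane curve $P_2(x,x',\tau_0)=0$ therefore has a component $\Gamma$ along which $\partial_xP_2\not\equiv0$. The local ring of $Z_2$ along $\Gamma$ is a discrete valuation ring, with uniformizer $\varpi=\tau^q-\tau$ and residue field $k(\Gamma)$.

Put $e'=\deg\Gamma\le e$. Both factors of $M$ are irreducible of degree $q>e'$, so neither vanishes on $\Gamma$. Thus, $\Psi=M/\varpi^r$ has a pole of order $r$. The equation for $\phi$ forces $p\mid r$ and $\alpha M|_\Gamma=(\phi\varpi^{r/p})^p|_\Gamma$. Hence, $M$ is a $p$-th power in $k(\Gamma)$.

\emph{Step 2: zeros and poles of $M$.} Work on the smooth projective model of $\Gamma$. We have
\[
0=dM=(x'-x^q)\,dx+(x-x'^q)\,dx'.
\]
At least one of $dx,dx'$ is nonzero, and so both are. The functions $x,x'$ have degree at most $e'$, and the genus $\gamma$ satisfies $2\gamma-2\le e'(e'-3)$. Each of $dx,dx'$ therefore has at most $2\gamma-2+2e'\le e'^2$ zeros.

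Consider a zero $z$ of $M$ at which $x$ and $x'$ are regular. Let $i$ and $i'$ be the orders of $x-x(z)$ and $x'-x'(z)$. They lie between $1$ and $e'<q$. Hence, $x-x'^q$ has order $0$ or $i$, and $x'-x^q$ has order $0$ or $i'$. Since $p$ divides $\ord_zM$, we get $3\le\ord_zM\le i+i'$. It follows that
\[
\ord_zM\le3(i+i'-2)\le3(\ord_zdx+\ord_zdx').
\]
So $M$ has at most $6e'^2$ such zeros, counted with multiplicity.

At any other place, let $\nu$ be the larger of the pole orders of $x$ and $x'$. Then $1\le\nu<q$, and these numbers sum to $e'$. If $x$ has a pole of order $\nu$, then $x'-x^q$ has a pole of order $q\nu$. Also, $x-x'^q$ has a pole, since the order of $x'^q$ is a multiple of $q$. The other case is symmetric. Thus, $M$ has no zeros at these places, and it has at least $qe'$ poles. We conclude that $qe'\le6e'^2$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:allq}
In case \textup{(P)}, let $G=P(y)$, where $P$ is irreducible of degree less than $q/6$ and is not identically zero on $\cT$. Then every $X_i$ is invariant.
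\end{lemma}

\begin{proof}
Every $X_i$ meets the chart $v=(1,\zeta)^{\mathsf T}$. By the proof of Lemma~\ref{lem:T}, each level set of $t$ in this chart is irreducible, and it is clearly invariant. This deals with the components on which $t$ is constant, and in particular with the case $P\in k[t]$.

Any other component meets the open set where $t^q\ne t$. There the equations of $\cT$ are
\[
\zeta^q=\frac{x-x'^q}{t^q-t},\qquad c^q-c=\Psi.
\]
So this part of $\{P=0\}\cap\cT$ is homeomorphic to the finite \'etale cover $c^q-c=\Psi$ of $Z\cap\{t^q\ne t\}$. It suffices to show that this cover is irreducible.

If it is not, its Galois group over $k(Z)$ is a proper subgroup of $\F_q$. That subgroup lies in the kernel of $s\mapsto\operatorname{Tr}_{\F_q/\F_p}(\alpha s)$ for some $\alpha\in\F_q^\times$. Then $\phi=\alpha c+(\alpha c)^p+\dots+(\alpha c)^{q/p}$ belongs to $k(Z)$ and satisfies $\phi^p-\phi=\alpha\Psi$. This contradicts Lemma~\ref{lem:AS}.
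\end{proof}

\section{The sharp estimates in dimension three}\label{sec:three}

\subsection{The trace inequality and the strong endpoint}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Degrees and multiplicities are additive in products, so we may assume that $P$ is irreducible. Take $G=P(y)$ and $a=0$.

We claim that no $y\in V$ is exceptional. Consider the polynomial
\[
P\left(y+\lambda\begin{pmatrix}\zeta\zeta'&-\zeta'\\-\zeta&1\end{pmatrix}\right)\in k[\lambda,\zeta,\zeta'].
\]
It is nonzero, because the matrices of rank one have dense image in $M_2(k)/kH$. Its degree in $\zeta$ is less than $q$, so it remains nonzero after the substitution $\zeta'=\zeta^q$. This substitution turns the matrix into $N((1,\zeta)^{\mathsf T})$, and the claim follows. In particular, $P$ is not identically zero on $\cT$.

We have $\mu_y\ge\mult_y(P)$, and $n\le\deg P$ by \eqref{eq:n}. The components are invariant by Lemma~\ref{lem:prime} or Lemma~\ref{lem:allq}. Since $2q/(q-1)\le3$, Proposition~\ref{prop:cover} gives
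\[
\|\widehat g\|_{L^2(S,d\sigma)}^2\le3\deg P\sum_{y:\,P(y)=0}\frac{|g(y)|^2}{\mult_y(P)}
\]
for every $g$ supported on the zeros of $P$. The theorem is the dual of this inequality.
\end{proof}

\begin{proposition}\label{prop:L3}
For $S$ as in Theorem~\ref{thm:trace}, we have $\|(f\,d\sigma)^\vee\|_3\le6\|f\|_{L^2(S,d\sigma)}$.
\end{proposition}

\begin{proof}
Normalize $\|f\|_{L^2(S,d\sigma)}=1$, and put $u=(f\,d\sigma)^\vee$. Set
\[
\kappa=\frac q{13},\qquad m_y=\Big\lfloor\frac{\kappa|u(y)|}{\|u\|_3}\Big\rfloor,\qquad e=\lfloor2\kappa\rfloor<\frac q6.
\]
Vanishing to order $m_y$ at every $y$ imposes $\sum_y\binom{m_y+2}3\le\sum_ym_y^3\le\kappa^3$ linear conditions. The polynomials of degree at most $e$ form a space of dimension $\binom{e+3}3>\kappa^3$. Some nonzero $P$ in this space therefore has $\mult_y(P)\ge m_y$ for all $y$. Theorem~\ref{thm:trace} and \eqref{eq:planch} give
\[
\kappa\|u\|_3^2\le\sum_y(m_y+1)|u(y)|^2\le6\kappa+\frac32q.
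\]
Hence, $\|u\|_3^2<26$.
\end{proof}

\subsection{The localized estimate}

\begin{proof}[Proof of Theorem~\ref{thm:local} for $d=3$]
Let $q=p$ and $A\subseteq V$. Put
\[
l=\frac{p-1}2,\qquad j=\Big\lfloor3\sqrt{|A|/p}\Big\rfloor.
\]
If $j>l$, the result follows from \eqref{eq:planch}. Assume that $j\le l$.

\emph{Construction of the polynomial.} Define
\[
D(v,\omega)=\det(\omega v,Hv).
\]
This is quadratic in $v$ and linear in $\omega$. It is unchanged when a multiple of $H$ or of $N(v)$ is added to $\omega$. Choose linear forms $y_1,y_2$ on $V\otimes k$ such that $D,y_1,y_2$ are linearly independent over $k(v_1,v_2)$. Consider the span of the polynomials
\[
\varphi(v)\,D^iy_1^{i_1}y_2^{i_2},\qquad0\le i\le l,\quad i_1+i_2\le j,
\]
where $\varphi$ is a form of degree $4l-2i$. Its elements are homogeneous of degree $a=4l\le2p$ in $v$. Its dimension is
\[
\binom{j+2}2(l+1)(3l+1)>\frac{9|A|}{2p}\cdot\frac p2\cdot(3l+1)\ge(4l+1)|A|.
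\]
Requiring $G(v,y)=0$ identically in $v$ imposes $4l+1$ linear conditions for each $y\in A$. So the span contains a nonzero $G$ that vanishes on $C_y$ for all $y\in A$. Since $D$ is constant on the fibres of $\pi$, the right side of \eqref{eq:n} is at most $j$.

\emph{The exceptional points.} For $v=(1,\zeta)^{\mathsf T}$, define a second linear form $\overline D$ by
\[
\begin{array}{lll}
\text{(P)}&D=-(x'+t\zeta),&\overline D=-(x+t\zeta^p);\\[1mm]
\text{(S)}&D=x\zeta^2+(c-t)\zeta-x',\quad&\overline D=x'\zeta^{2p}+(c-t)\zeta^p-x.
\end{array}
\]
Both forms vanish at $H$ and $N(v)$, and $\overline D(y)=D(y)^p$ for $y\in V$. Fix a general $\zeta\in k^\times$. Then $G(v,\cdot)\ne0$, the forms $D,\overline D$ are independent, and $D$ is injective on the finite set $V$.

Choose a linear form $z$ on $M_2(k)/kH$ with $z(N(v))=1$, and write
\[
G(v,\cdot)=\sum_iz^iG_i(D,\overline D).
\]
Each $G_i$ has degree at most $l+j<p$ in $D$ and at most $j$ in $\overline D$. Take a nonzero $G_i$. Then $G_i(T,T^p)\in k[T]$ is nonzero and has degree less than $p(j+1)$. If $y\in V$ is exceptional, $D(y)$ is a root of this polynomial. Thus, fewer than $p(j+1)$ points of $V$ are exceptional. In particular, $G$ is not identically zero on $\cT$.

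\emph{Conclusion.} Let $A_0$ be the set of exceptional points of $A$. By \eqref{eq:ST}, $K_S(A_0)\lesssim j+1$. Since $n\le j<p$, Lemma~\ref{lem:prime} applies. Proposition~\ref{prop:cover} then gives
\[
K_S(A\setminus A_0)\le\frac{4pj}{p-1}\le6j.
\]
By \eqref{eq:K}, $K_S(A)\le K_S(A_0)+K_S(A\setminus A_0)\lesssim1+\sqrt{|A|/p}$.
\end{proof}

We need a form of this estimate that does not mention the support.

\begin{lemma}\label{lem:weighted}
For every elliptic sphere or paraboloid $S\subseteq\F_p^3$ and every $g$,
\[
\|\widehat g\|_{L^2(S,d\sigma)}^2\lesssim\|g\|_2^2+p^{-1/2}\|g\|_1\|g\|_2.
\]
\end{lemma}

\begin{proof}
List the points in decreasing order of $|g|$. Let $g_0$ be the restriction of $g$ to the first $p$ points. For $i\ge1$, let $g_i$ be its restriction to the positions in $(2^{i-1}p,2^ip]$. The estimate just proved gives $\|\widehat{g_i}\|_{L^2(S,d\sigma)}\lesssim2^{i/4}\|g_i\|_2$. For $i\ge1$, we have $\|g_i\|_\infty\le\|g\|_1/(2^{i-1}p)$, and hence
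\[
\|g_i\|_2\lesssim\min\{\|g\|_2,\ (2^ip)^{-1/2}\|g\|_1\}.
\]
Summing two geometric series gives $\sum_{i\ge1}2^{i/4}\|g_i\|_2\lesssim p^{-1/4}(\|g\|_1\|g\|_2)^{1/2}$.
\end{proof}

\section{Higher dimensions and sharpness}\label{sec:higher}

\subsection{Averaging over isotropic subspaces}

\begin{proposition}\label{prop:slice}
Let $m\ge1$, let $S\subseteq\F_q^{2m+3}$ be an elliptic sphere or paraboloid, and let $g:\F_q^{2m+3}\to\C$. There is a random three-dimensional elliptic quadric $S'$ of the same kind, and a random finite family of functions $g_a$ on $\F_q^3$, such that
\begin{align}
\|\widehat g\|_{L^2(S,d\sigma)}^2&=\E\sum_a\|\widehat{g_a}\|_{L^2(S',d\sigma)}^2,\label{eq:s1}\\
\E\sum_a\|g_a\|_1^2&\lesssim\|g\|_2^2+q^{-m}\|g\|_1^2,\label{eq:s2}\\
\E\sum_a\|g_a\|_2^2&\lesssim\|g\|_2^2+q^{-m-3}\|g\|_1^2.\label{eq:s3}
\end{align}
\end{proposition}

\begin{proof}
Let $W$ be the space on which $Q$ is defined. Let $U\subseteq W$ be a uniformly random totally isotropic subspace of dimension $m$. The form induced on $U^\perp/U$ is Witt equivalent to $Q$, so it defines an elliptic quadric $S'$ of the same kind as $S$.

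By Witt's theorem, the orthogonal group is transitive on the nonzero vectors of each level set of $Q$. Each level set has $\gtrsim|W|/q$ nonzero vectors, and at most $2|U^\perp|/q$ of them lie in $U^\perp$. Therefore,
\begin{equation}\label{eq:prob}
\Pr(z\in U^\perp)\lesssim q^{-m},\qquad z\ne0.
\end{equation}
Let $a$ run over representatives of $W/U^\perp$.

\emph{Spheres.} For $w\in U^\perp/U$, put $g_a(w)=\sum_{z\in w}g(a+z)$. If $\xi\in U^\perp$ has class $\bar\xi$, then
\[
\widehat g(\xi)=\sum_a\chi(-B(a,\xi))\,\widehat{g_a}(\bar\xi).
\]
The points $a$ give distinct characters of $U$. So the mean of $|\widehat g|^2$ over $\xi+U$ is $\sum_a|\widehat{g_a}(\bar\xi)|^2$. The set $S\cap U^\perp$ is the inverse image of $S'$. By transitivity, a uniform point of $S\cap U^\perp$ is, after averaging over $U$, uniform on $S$. This proves \eqref{eq:s1}.

Next, $\sum_a\|g_a\|_1^2\le\sum_{x-x'\in U^\perp}|g(x)||g(x')|$, and \eqref{eq:prob} gives \eqref{eq:s2}. Similarly, $\sum_a\|g_a\|_2^2\le\sum_{x-x'\in U}|g(x)||g(x')|$. A nonzero null vector lies in $U$ with probability $(q^m-1)/(q^{2m+2}-1)\le q^{-m-2}$. Lemma~\ref{lem:kernel} and Plancherel's theorem give
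\[
\sum_{Q(x-x')=0}|g(x)||g(x')|\le q^{-1}\|g\|_1^2+q^{m+1}\|g\|_2^2.
\]
This proves \eqref{eq:s3}.

\emph{Paraboloids.} Choose $\xi_0\in W$ uniformly and independently of $U$. Define $g'$ on $W\times\F$ by
\[
g'(x+2t\xi_0,t)=g(x,t)\chi(-B(x,\xi_0)-tQ(\xi_0)).
\]
Then $\widehat{g'}(\xi,Q(\xi))=\widehat g(\xi_0+\xi,Q(\xi_0+\xi))$. Put $g_a(w,t)=\sum_{z\in w}g'(a+z,t)$. For $\xi\in U^\perp$, the point $\xi_0+\xi$ is uniform on $W$, and \eqref{eq:s1} follows as before.

Two distinct points $(x,t),(x',t')$ contribute to the same $g_a$ when $x-x'+2(t-t')\xi_0\in U^\perp$. This has probability $q^{-m}$ if $t\ne t'$, and $O(q^{-m})$ by \eqref{eq:prob} if $t=t'$. This gives \eqref{eq:s2}. Finally,
\[
\sum_a\|g_a\|_2^2=\sum_t\sum_{x-x'\in U}g(x,t)\overline{g(x',t)}\,\chi(-B(x-x',\xi_0)),
\]
and the mean of this over $\xi_0$ is $\|g\|_2^2$.
\end{proof}

Suppose that $g$ is supported on $A$, with $|A|\le q^{m+3}$. Then $\|g\|_1^2\le|A|\|g\|_2^2$, and the proposition gives
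\begin{equation}\label{eq:moments}
\E\sum_a\|g_a\|_1^2\lesssim\Big(1+\frac{|A|}{q^m}\Big)\|g\|_2^2,\qquad\E\sum_a\|g_a\|_2^2\lesssim\|g\|_2^2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:local} for $d\ge5$]
Recall that $(d-1)/2=m+1$. If $|A|>p^{m+3}$, use \eqref{eq:planch}. Otherwise, apply Lemma~\ref{lem:weighted} to each term in \eqref{eq:s1}. The Cauchy--Schwarz inequality and \eqref{eq:moments} give
\[
K_S(A)\lesssim1+p^{-1/2}\Big(1+\frac{|A|}{p^m}\Big)^{1/2}\lesssim1+\sqrt{\frac{|A|}{p^{m+1}}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Put $r_0=(2d+6)/(d+1)=(2m+6)/(m+2)$. Norms for counting measure decrease with the exponent, so it is enough to prove the estimate at $r_0$. For $m=0$, this is Proposition~\ref{prop:L3}.

Let $m\ge1$, so that $2<r_0<3$. The dual of Proposition~\ref{prop:L3} gives
\[
\|\widehat{g_a}\|_{L^2(S',d\sigma)}^2\lesssim\|g_a\|_{3/2}^2\le\|g_a\|_1^{2/3}\|g_a\|_2^{4/3}.
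\]
By \eqref{eq:s1}, H\"older's inequality and \eqref{eq:moments},
\[
K_S(A)\lesssim1+(|A|/q^m)^{1/3}
\]
when $|A|\le q^{m+3}$. For larger $A$, this follows from \eqref{eq:planch}.

Let $\|f\|_{L^2(S,d\sigma)}=1$ and $u=(f\,d\sigma)^\vee$, so that $|u|\le1$. Taking $A=\{|u|>\lambda\}$ gives
\[
|\{|u|>\lambda\}|\lesssim\lambda^{-2}+q^{-m/2}\lambda^{-3}.
\]
Put $\lambda_0=q^{-(m+2)/2}$. Use \eqref{eq:planch} below $\lambda_0$ and the last bound above it. We get
\[
\|u\|_{r_0}^{r_0}\lesssim q\lambda_0^{r_0-2}+\int_{\lambda_0}^1\big(\lambda^{r_0-3}+q^{-m/2}\lambda^{r_0-4}\big)\,d\lambda
\lesssim q\lambda_0^{r_0-2}+1+q^{-m/2}\lambda_0^{r_0-3}=3.
\]

For necessity, let $f$ be the indicator of an affine $m$-dimensional subspace of $S$. Its extension has modulus $q^m/|S|$ on $q^{m+3}$ points. The ratio of the two norms is comparable to $q^{(m+3)/r-(m+2)/2}$, which is bounded only if $r\ge r_0$.
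\end{proof}

\subsection{Sharpness of the localized estimate}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The upper bound follows from Theorem~\ref{thm:local} and \eqref{eq:planch}. A single point shows that $\Lambda_S\ge0$, and $\Lambda_S$ is nondecreasing. It remains to give an example for each $N=p^\vartheta$ with $m+1\le\vartheta\le m+3$.

Since $p\equiv3\pmod4$, we may take $Q=\sum_{i=1}^m\alpha_i\beta_i+\xi_1^2+\xi_2^2$. Use the dot product in these coordinates, and take $\chi(s)=e^{2\pi is/p}$. Put $R=\lceil(p^{m+3}/N)^{1/4}\rceil\le\lceil\sqrt p\rceil$. Let $f$ be the indicator of the set where $\beta=0$, $\alpha$ is arbitrary and $0\le\xi_1,\xi_2<R$. Then $\|f\|_{L^2(S,d\sigma)}^2=p^{-m-2}R^2$.

Consider the physical points whose coordinates dual to $\alpha$ vanish, whose coordinates dual to $\beta$ are arbitrary, and for which
\[
0\le x_1,x_2\le\frac p{20R},\qquad0\le t\le\frac p{20R^2}.
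\]
There are $\gtrsim p^{m+3}/R^4\gtrsim N$ such points. At each of them, all the phases in $(f\,d\sigma)^\vee$ lie in $[0,2\pi/5]$. Hence, $|(f\,d\sigma)^\vee|\gtrsim p^{-m-2}R^2$ there. Choose a set $A$ of these points with $N\lesssim|A|\le N$. Then
\[
K_S(A)\gtrsim Np^{-m-2}R^2\gtrsim\sqrt{N/p^{m+1}}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:subfield}
Let $q=p^3$ with $p\equiv3\pmod4$, and let $S$ be the standard paraboloid in $\F_q^3$. Take the canonical character, let $f$ be the indicator of $\xi\in\F_p^2$, and let $A=(\ker\operatorname{Tr}_{\F_q/\F_p})^3$. Then $|A|=p^6$ and $K_S(A)\ge p^2=|A|^{1/3}$, whereas $\sqrt{|A|/q}=p^{3/2}$. So Theorem~\ref{thm:local} does not extend to all finite fields.
\end{remark}

\section{The pinned distance theorem}\label{sec:pinned}

We use the usual expansion of pinned distance counts over spheres, as in \cite{CEHIK,PX4}. In odd dimensions, \eqref{eq:salie} shows that the variation of these counts over one square class depends only on the radii in that class.

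\begin{proof}[Proof of Theorem~\ref{thm:pinned}]
Put
\[
\nu_y(t)=|\{x\in E:Q(x-y)=t\}|,\qquad\Phi_j(y)=\sum_{\xi\in S_j}\widehat{\1_E}(\xi)\chi(B(y,\xi)).
\]
Fix $t_0\in\cE$. For $s\ne0$, Fourier inversion and \eqref{eq:salie}, with $z=sw$, give
\[
\nu_y(t_0s^2)=\frac{|E|}p+\epsilon\,\eta(t_0)\,p^{-(d+1)/2}\sum_{w\in\F}\chi(sw)\,\Phi_{w^2/t_0}(y).
\]
The term $w=0$ does not depend on $s$. As $s$ and $w$ run over $\F^\times$, each of $t_0s^2$ and $w^2/t_0$ covers $\cE$ twice. Let $\bar\nu_y$ be the mean of $\nu_y$ over $\cE$. The mean minimizes the sum of squared deviations, so Parseval's identity in $s$ gives
\[
\sum_{t\in\cE}(\nu_y(t)-\bar\nu_y)^2\le p^{-d}\sum_{j\in\cE}|\Phi_j(y)|^2.
\]

Put $K=1+\sqrt{|F|/p^{(d-1)/2}}$. We have $\Phi_j=|S_j|(\widehat{\1_E}\,d\sigma)^\vee$. For $j\in\cE$, Theorem~\ref{thm:local} therefore gives
\[
\sum_{y\in F}|\Phi_j(y)|^2\lesssim Kp^{d-1}\sum_{\xi\in S_j}|\widehat{\1_E}(\xi)|^2.
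\]
Summing over $j$ and using Plancherel's theorem, we obtain
\[
\sum_{y\in F}\sum_{t\in\cE}(\nu_y(t)-\bar\nu_y)^2\lesssim Kp^{d-1}|E|.
\]
If $y$ satisfies neither (i) nor (ii), then $\bar\nu_y\ge\delta|E|/p$, and $\nu_y(t)=0$ for more than $\delta p$ values $t\in\cE$. Its inner sum is at least $\delta^3|E|^2/p$. There are thus $O(\delta^{-3}Kp^d/|E|)$ such pins. When $F=E$ and $|E|\ge p^{(d-1)/2}$, their proportion is $O\big(\delta^{-3}(p^{d/2+1/6}/|E|)^{3/2}\big)$.
\end{proof}

\section{Further remarks}

For spheres, Theorem~\ref{thm:global} is proved only over prime fields. The missing step over $\F_q$ is the analogue of Lemma~\ref{lem:allq} in case (S). All the other arguments for that theorem apply unchanged.

The example in Theorem~\ref{thm:sharp} uses the fact that a paraboloid contains many points with small integer coordinates. For elliptic spheres, we have shown that $\Lambda_S\le\Lambda_{\rm ell}+O(1/\log p)$, but we do not know whether equality holds in the middle range.

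We make no claim about the even-dimensional localized problem of \cite{PX4}, or about pinned distances at the exponent $d/2$.

\end{document}
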